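\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks]{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\XG}{X_{\Gamma}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}

\title{Quantum correlations beyond twice the Ehrenfest time\\
for compact hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Two functions on a compact hyperbolic manifold have a classical time
correlation, defined by the geodesic flow, and a quantum one, defined by
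the wave group in a spectral window of unit length around a frequency $T$.
We prove in every dimension that the two agree, with a power saving, for
times up to $(3-\epsilon)\log T$. This passes the critical time $2\log T$,
at which the analogous statement for quantized cat maps can fail. We deduce
cancellation in the wave trace over the same range of times, and we obtain
explicit constants in the logarithmic bounds for the Weyl remainder and for
the quantum variance. No arithmetic assumption is made.\\

\textit{2020 Mathematics Subject Classification:} Primary 58J51; Secondary
81Q50, 11F72, 58J50.\\

\textit{Key words and phrases:} quantum mixing, Ehrenfest time, hyperbolic
manifolds, closed geodesics, large sieve, wave trace.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the length of time for which the wave group of
a compact hyperbolic manifold inherits the mixing of the geodesic flow. We
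begin by recalling the time scales involved.

Let the curvature be $-1$ and let $T$ be the frequency. We call $\log T$
the \emph{Ehrenfest time}. For fixed times, quantum correlations converge
to classical ones as $T\rightarrow\infty$ (\cite{FP}, \cite{Z90}). Egorov's
theorem remains valid for logarithmic times \cite{BoR}, in our setting for
$|t|\leq(\frac12-\epsilon)\log T$ \cite{AN}. Propagating one observable
forward and the other backward, one reaches correlations at times just
below $\log T$. The anisotropic calculus of \cite{DZ}, \cite{DJ} describes
a single observable for times up to $(1-\epsilon)\log T$, so that it does
not apply to two observables which are $2\log T$ or more apart. For the
equidistribution of Lagrangian states up to the Ehrenfest time we refer to
\cite{Sc05}.

The time $2\log T$ is a true obstruction for arguments which use only
hyperbolicity. Along suitable sequences of Planck constants, the propagator
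of a quantized cat map is a scalar at twice the Ehrenfest time \cite{BDB}.
All correlations then return to their initial values, and this revival
produces the scarred eigenstates of \cite{FNDB}. Semiclassical formulas are
available for longer times (\cite{Fa}, \cite{Sc07}), but they are sums over
so many orbits that a termwise estimate of the trace is worse than the
trivial bound. Faure \cite{Fa} singles out twice the Ehrenfest time as the
critical time and leaves open whether the phenomena seen there for cat maps
occur in nonlinear hyperbolic systems. We show that on hyperbolic manifolds
there is no revival at this time.

We work in the following setting. Let $X$ be the real hyperbolic space of
dimension $n=d+1\geq2$, let $G$ be its group of orientation preserving
isometries, and let $\Gamma\subset G$ be a torsion free cocompact lattice.
On $\XG=\Gamma\backslash X$ we choose an orthonormal basis $\{\phi_j\}$ of
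real eigenfunctions,
\[
-\Delta\phi_j=(\lambda_j^2+d^2/4)\,\phi_j .
\]
All but finitely many $\lambda_j$ are real, and we take these to be
nonnegative. The number $N(T)$ of $j$ with $0\leq\lambda_j\leq T$ is
asymptotic to
\[
N_0(T):=\frac{b_n\vol(\XG)}{2\pi n}\,T^n,\qquad
b_n:=\frac{\vol(S^d)}{(2\pi)^d}.
\]
The spectral window is given by
\[
h(t)=\int_{\rr}w(u)e^{itu}\,du,\qquad w\in C_c^{\infty}(-\epsilon_0,\epsilon_0),
\]
where $\epsilon_0>0$ depends only on the systole of $\XG$ (see
\eqref{eps0}). For real $f_1,f_2\in C^{\infty}(\XG)$ the \emph{quantum
correlation} at time $R$ is
\[
Q_T(R):=\sum_{\lambda_j,\lambda_k\geq0}h(\lambda_j-T)\overline{h(\lambda_k-T)}\,
e^{iR(\lambda_j-\lambda_k)}
\langle f_1\phi_j,\phi_k\rangle\langle f_2\phi_k,\phi_j\rangle .
\]
Its trivial bound is $O(T^d)$. The \emph{classical correlation} is
\[
C(s):=\int_{S\XG}f_1(v)f_2(g^sv)\,dv,
\]
where $g^s$ is the geodesic flow and the Liouville measure $dv$ has total
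mass $\vol(\XG)$. Our main result compares the two:

\begin{thm}\label{correlation}
Put $\theta=d/(3d+2)$ and let $\epsilon>0$. Uniformly for
$1\leq R\leq3\log T$,
\[
Q_T(R)=b_nT^d\int_{\rr}|w(s-R)|^2\,C(s)\,ds
+O\Big(T^{d+\epsilon}\big(e^R/T^3\big)^{\theta}\Big).
\]
\end{thm}

The proof is uniform enough to allow functions supported in shrinking
balls. This leads to a bound for the wave trace, for which a termwise
estimate in the Selberg trace formula is nontrivial only when $R<2\log T$.

\begin{thm}\label{trace}
Put $\kappa=\dfrac{d^2}{2(d+2)(3d+1)}$ and let $\epsilon>0$. Uniformly for
$1\leq R\leq3\log T$,
\[
\sum_{\lambda_j\geq0}h(\lambda_j-T)e^{iR\lambda_j}
=O\Big(T^{d+\epsilon}\big(e^R/T^3\big)^{\kappa}\Big).
\]
\end{thm}

Finally we turn to two classical logarithmic estimates. One is
$N(T)-N_0(T)=O(T^d/\log T)$, due to B\'erard \cite{Be} and, for surfaces,
also to Hejhal \cite{Hej} and Randol \cite{Ra}. The other is Zelditch's
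bound $O(1/\log T)$ for the quantum variance \cite{Z94}. In both, the
constant is inversely proportional to the number of Ehrenfest times that
one controls.

\begin{thm}\label{constants}
\begin{itemize}
\item[(i)] The remainder in Weyl's law satisfies
\[
\limsup_{T\rightarrow\infty}\frac{\log T}{T^d}\,|N(T)-N_0(T)|
\leq\frac{b_n\vol(\XG)}{6}.
\]
\item[(ii)] If $f_1=f_2=f$ has mean zero, then
\[
\limsup_{T\rightarrow\infty}\frac{\log T}{N(T)}\sum_{0\leq\lambda_j\leq T}
\langle f\phi_j,\phi_j\rangle^2\leq\frac{1}{3\vol(\XG)}\int_{\rr}C(s)\,ds .
\]
\end{itemize}
\end{thm}

With the termwise estimate, the argument for (i) gives $1/4$ in place of
$1/6$. We do not improve the orders of magnitude in (i) and (ii), and our
method gives nothing for $R>3\log T$. The exponents $\theta$ and $\kappa$
have not been optimized.

The correlation $Q_T(R)$ is a sum over pairs of geodesic segments with
common endpoints. Two distinct segments determine a closed geodesic, and
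their contribution is an oscillatory integral which takes place near the
boundary of $X$. In Section \ref{section phase} we estimate this integral
as a bilinear form. In Section \ref{section sieve} we prove a large sieve
inequality which allows us to sum over the closed geodesics without loss.
It rests on replacing a period by an average over nearby translates, an
idea we take from Bernstein and Reznikov (\cite{BR}, \cite{Re}).

\section{Preliminaries}\label{section prelim}

We fix notation and compute the kernel of the localized wave group.
Throughout, $T$ is large. Implied constants may depend on $\Gamma$, on
$\epsilon$, and on bounds for finitely many derivatives of $w$ and of the
other test functions involved. A quantity is called \emph{negligible} if it
is $O(T^{-J})$ for an exponent $J$ which may be prescribed in advance.

\subsection*{The Upper Half-Space}

We write $z=(p,y)$ and $z'=(q,y')$ for points of $X=\rr^d\times(0,\infty)$,
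and $|z|$ for the euclidean norm. The volume element is
$dz=y^{-n}\,dp\,dy$, and
\begin{equation}\label{distance}
2\cosh\dist(z,z')=\frac{|z|^2-2\langle p,q\rangle+|z'|^2}{yy'} .
\end{equation}
The group $G$ contains the rotation group $M=SO(d)$, the group $A$ of
dilations $a_sz=e^sz$, and for $x\in\rr^d$ the maps
\begin{equation}\label{nbar}
n_xz=z+x,\qquad
\overline{n}_xz=\frac{z+|z|^2x}{1+2\langle x,p\rangle+|x|^2|z|^2}.
\end{equation}
The map $(s,m,x,x')\mapsto a_sm\,n_x\overline{n}_{x'}$ is a diffeomorphism
onto an open subset of $G$. In these coordinates Haar measure is a multiple
of $ds\,dm\,dx\,dx'$ (\cite{Hel}, Ch.~I, \S5).

\subsection*{Closed Geodesics}

Let $\cC$ be a set of representatives for the nontrivial conjugacy classes
of $\Gamma$. Each $\sigma\in\cC$ can be written as
\[
\sigma=g_{\sigma}a_{\ell_{\sigma}}m_{\sigma}g_{\sigma}^{-1},\qquad
g_{\sigma}\in G,\quad\ell_{\sigma}>0,\quad m_{\sigma}\in M .
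\]
Its centralizer $\Gamma_{\sigma}$ is infinite cyclic, and we denote the
translation length of a generator by $\ell_{\sigma}^*$. The number of
$\sigma\in\cC$ with $\ell_{\sigma}\leq\ell$ is $O(e^{d\ell})$. For
$Y\geq1$ we put
\[
\cC_Y:=\{\sigma\in\cC:\ Y/2<e^{\ell_{\sigma}/2}\leq Y\}.
\]
With $\ell_{\min}:=\min\ell_{\sigma}$ we fix $\epsilon_0$ such that
\begin{equation}\label{eps0}
0<\epsilon_0\leq1/10,\qquad8\epsilon_0<\ell_{\min},\qquad
e^{7\epsilon_0}<\cosh\ell_{\min}.
\end{equation}

\subsection*{Spherical Transform and Trace Formula}

We use the following standard facts (\cite{Hel}, Ch.~IV; \cite{Ko}). The
spherical functions of $X$ are
\begin{equation}\label{mehler}
\Phi_t(r)=c_n(\sinh r)^{1-d}\int_{-r}^{r}e^{-itu}(\cosh r-\cosh u)^{d/2-1}\,du ,
\end{equation}
and $0<\Phi_0\leq1$. The Plancherel density $P(t)$ is an even symbol of
order $d$ with $P(t)=\frac{b_n}{2\pi}t^d+O(t^{d-2})$ as
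$t\rightarrow+\infty$. Let $H(t)=\int\widehat{H}(u)e^{itu}\,du$, where
$\widehat{H}$ is smooth, even and supported in $[-a,a]$. Then
\[
k(r)=\int_0^{\infty}H(t)\Phi_t(r)P(t)\,dt
\]
vanishes for $r\geq a$. Its squared norm in $L^2(X)$ is
$\int_0^{\infty}|H|^2P\,dt$, and
\begin{equation}\label{pretrace}
K(z,z'):=\sum_{\gamma\in\Gamma}k(\dist(z,\gamma z'))
=\sum_jH(\lambda_j)\phi_j(z)\phi_j(z').
\end{equation}
The Selberg trace formula \cite{Ga} states that
\begin{equation}\label{selberg}
\sum_jH(\lambda_j)=\vol(\XG)\int_0^{\infty}H(t)P(t)\,dt
+\sum_{\sigma\in\cC}c_{\sigma}\widehat{H}(\ell_{\sigma})
\end{equation}
with numbers $c_{\sigma}>0$ which do not depend on $H$. We also need the
bound
\begin{equation}\label{local weyl}
\sum_{|\lambda_j-t|\leq1}\phi_j(z)^2\ll(1+t)^d\qquad(t\geq0,\ z\in\XG),
\end{equation}
which is part of the local Weyl law \cite{Ho68}.

\subsection*{The Kernel of the Wave Group}

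From here to the end of Section \ref{section trace} we assume
$1\leq R\leq3\log T$ and take
\begin{equation}\label{H}
H(t)=h(t-T)e^{i(t-T)R}+h(-t-T)e^{i(-t-T)R}.
\end{equation}
Thus $\widehat{H}(u)=w(u-R)e^{-iTu}$ for $u\geq0$. In all spectral sums
below, the second term of \eqref{H} and the nonreal $\lambda_j$ make a
negligible contribution.

\begin{lem}\label{kernel}
Up to a uniformly negligible function supported in $r\leq R+1$, the kernel
$k$ equals
\[
k_0(r)=T^{d/2}(\sinh r)^{-d/2}e^{-iTr}\beta(r-R).
\]
Here $\beta$ stays in a bounded subset of
$C_c^{\infty}(-2\epsilon_0,2\epsilon_0)$ and
$\vol(S^d)|\beta|^2=b_n|w|^2+O(1/T)$. If $e^R\geq T^{1/2}$, then also
\begin{equation}\label{kernel cosh}
k_0(r)=T^{d/2}e^{-dR/2}(2\cosh r)^{-iT}\beta_1\big(\log(2\cosh r)-R\big),
\end{equation}
where $\beta_1$ stays in a bounded subset of
$C_c^{\infty}(-3\epsilon_0,3\epsilon_0)$.
\end{lem}

\begin{proof}
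A Taylor expansion of $P$ at $T$ shows that, up to a uniformly negligible
error,
\[
\int_{\rr}h(t-T)e^{i(t-T)R}e^{-itu}P(t)\,dt=T^de^{-iTu}w_T(u-R),
\]
where $w_T=b_nw+O(1/T)$ is a finite combination of derivatives of $w$ with
bounded coefficients. We insert this in \eqref{mehler}. The result vanishes
for $r\leq R-\epsilon_0$, while $k$ itself vanishes for
$r\geq R+\epsilon_0$. So we may multiply by a cutoff supported in
$|r-R|<2\epsilon_0$.

In this range put $u=r-v$, so that $0\leq v\leq3\epsilon_0$. We have
$\cosh r-\cosh u=v\,a(r,v)\sinh r$, where $a$ is bounded below, has bounded
derivatives, and $a(r,0)=1$. We obtain
\[
c_nT^d(\sinh r)^{-d/2}e^{-iTr}\int_0^{\infty}w_T(r-R-v)\,a(r,v)^{d/2-1}
v^{d/2-1}e^{iTv}\,dv .
\]
By the asymptotic expansion at the endpoint $v=0$, the integral is
$T^{-d/2}$ times a function of $r$ with bounded derivatives. This function
is a constant multiple of $w(r-R)$ up to $O(1/T)$. The modulus of the
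constant is determined by the Plancherel formula, since
$\int_0^{\infty}|H|^2P\,dt\sim b_nT^d\int|w|^2$.

For \eqref{kernel cosh} note that $T(r-\log(2\cosh r))$ and its derivatives
are $O(Te^{-2R})$ on the support of $k_0$.
\end{proof}

\section{The Phase Function of a Pair of Geodesics}\label{section phase}

In this section we study the difference of the distances from a point to
two other points which are related by a loxodromic element. In suitable
coordinates this difference gives rise to a compact family of phase
functions which are smooth up to the boundary of $X$.

\subsection*{Normalized Coordinates}

\begin{defn}
For $0\leq\delta\leq\delta_0:=e^{-\ell_{\min}/2}$, $m\in M$ and $z,z'$ in
the closed half-space, put
\[
D_+=|z'|^2-2\delta\langle p,mq\rangle+\delta^2|z|^2,\qquad
D_-=|z|^2-2\delta\langle p,q\rangle+\delta^2|z'|^2 ,
\]
and $F=\log(D_+/D_-)$. Let $\Sigma$ be the set of all $(z,z',\delta,m)$
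with
\[
1/4\leq|z|\leq4,\qquad e^{-7\epsilon_0}D_-\leq D_+\leq e^{7\epsilon_0}D_- .
\]
\end{defn}

If $\delta,y,y'>0$, then \eqref{distance} gives
\begin{equation}\label{two distances}
2\cosh\dist(z,\delta^{-1}mz')=\frac{D_+}{\delta yy'},\qquad
2\cosh\dist(z,\delta z')=\frac{D_-}{\delta yy'} .
\end{equation}

\begin{lem}\label{gradient}
The set $\Sigma$ is compact. On $\Sigma$ the quantities $|z'|$, $D_+$,
$D_-$ and the euclidean gradients $|\nabla_zF|$, $|\nabla_{z'}F|$ are
bounded above and below by positive constants.
\end{lem}

\begin{proof}
We have
\[
\big|\sqrt{D_+}-|z'|\big|\leq\delta|z|,\qquad
\big|\sqrt{D_-}-|z|\big|\leq\delta|z'| .
\]
Since $e^{7\epsilon_0}\delta_0^2<1$ by \eqref{eps0}, these inequalities
imply $|z'|\asymp|z|$ on $\Sigma$. They also imply
$\sqrt{D_+}+\sqrt{D_-}\geq(1-\delta_0)(|z|+|z'|)$. Hence $D_{\pm}\asymp1$,
the set $\Sigma$ is compact, and $F$ is smooth near $\Sigma$. It remains to
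see that the gradients do not vanish.

Fix a point of $\Sigma$ and let $\nu$ be the value of $D_+/D_-$ there. As a
function of $z'\in\rr^n$, the difference $D_+-\nu D_-$ is a quadratic
polynomial with positive definite leading term $(1-\nu\delta^2)|z'|^2$. We
claim that it is negative at $z'=\delta m^{-1}z$. At this point
$D_+=2\delta^2y^2$ and $D_->0$, which settles the case $\delta y=0$. If
$\delta y>0$, then \eqref{two distances} yields
\[
\frac{D_+}{D_-}=\frac{1}{\cosh\dist(z,\delta^2m^{-1}z)}
\leq\frac{1}{\cosh\ell_{\min}}<\nu .
\]
So the only critical point of the polynomial is not one of its zeros. At
the given point of $\Sigma$ we therefore have
$\nabla_{z'}F=D_+^{-1}\nabla_{z'}(D_+-\nu D_-)\neq0$. The assertion for
$\nabla_zF$ follows on exchanging $z$ with $z'$ and $m$ with $m^{-1}$.
\end{proof}

\subsection*{An Oscillatory Integral Operator on the Boundary}

Let $F_0(p,q)$ be the restriction of $F$ to $y=y'=0$. For given $\delta$
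and $m$, let $\Sigma_0$ be the corresponding slice of $\Sigma$. We define
$\psi$ by
\begin{equation}\label{psi}
F_0(p,q)=\log\frac{|\delta p-mq|^2}{|p-\delta q|^2}
=\log|q|^2-\log|p|^2-\delta\,\psi(p,q).
\end{equation}
By Lemma \ref{gradient}, all derivatives of $\psi$ are bounded on a
neighborhood of $\Sigma_0$ of fixed size, uniformly in $\delta$ and $m$.

\begin{prop}\label{oscillatory}
Let $\delta>0$ and $\tau\geq1$. Suppose that $\alpha$ is smooth, has
bounded derivatives, and is supported in $\Sigma_0$. Then the operator on
$L^2(\rr^d)$ with kernel $\alpha(p,q)e^{i\tau\psi(p,q)}$ has norm
$O(\tau^{-\theta})$, uniformly in $\delta$ and $m$.
\end{prop}

\begin{proof}
The Hessian of $v\mapsto\log|v|^2$ is $2|v|^{-2}S_v$, where $S_v$ is the
reflection in $v^{\perp}$. With $v_+=\delta p-mq$ and $v_-=p-\delta q$ we
find
\[
\partial_p\partial_q\psi=2|v_+|^{-2}S_{v_+}m-2|v_-|^{-2}S_{v_-}.
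\]
Both terms are multiples of orthogonal matrices. Hence on $\Sigma_0$ every
singular value of $\partial_p\partial_q\psi$ is at least
\begin{equation}\label{singular values}
2\big||v_+|^{-2}-|v_-|^{-2}\big|\asymp|F_0| .
\end{equation}

Let $0<\eta\leq1$. In each of the variables $p$ and $q$ we insert a smooth
partition of unity into cubes of side $c\eta$, where $c$ is a small
constant. Consider first the pieces on whose support $|F_0|\leq\eta$. Since
$F$ is even in $y$ and in $y'$, Lemma \ref{gradient} gives
$|\nabla_pF_0|\asymp|\nabla_qF_0|\asymp1$ on $\Sigma_0$. So the set
$\Sigma_0\cap\{|F_0|\leq\eta\}$ has sections of measure $O(\eta)$ in both
variables. By Schur's test the sum of these pieces has norm $O(\eta)$.

To each remaining piece we apply H\"ormander's $TT^*$ argument \cite{Ho73}.
If $c$ is small, \eqref{singular values} implies
\[
|\nabla_q(\psi(p,q)-\psi(p',q))|\gg\eta|p-p'|
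\]
on the cubes in question. The higher $q$-derivatives of this difference are
$O(|p-p'|)$, and the derivatives of order $j$ of the amplitude are
$O(\eta^{-j})$. Integration by parts in $q$ bounds the kernel of the piece
times its adjoint by $O(\eta^d(1+\tau\eta^2|p-p'|)^{-d-1})$. Thus the piece
has norm $O((\tau\eta)^{-d/2})$.

There are $O(\eta^{-d})$ cubes in each variable and they have bounded
overlap. The whole operator therefore has norm
$O(\eta+\eta^{-d}(\tau\eta)^{-d/2})$. We take $\eta=\tau^{-d/(3d+2)}$.
\end{proof}

\section{A Large Sieve over Closed Geodesics}\label{section sieve}

Formula \eqref{psi} indicates that an observable will be tested against
$|p|^{2iT}$ times a function of frequency $O(T\delta)$. We now show that on
average over the closed geodesics only a fraction $O(\delta^d)$ of its
$L^2$-mass is of this kind. In this section $f\in C(\XG)$ is real,
$\|f\|$ is its $L^2$-norm, and
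\[
1\leq Y\leq T,\qquad\Lambda:=T/Y,\qquad0<y_0\leq T^{-1/2}.
\]

\begin{defn}\label{seminorm}
Let $L\geq2$ be a constant, and let $\Omega_L$ be the set of $(p,y)$ for
which $|p|$ and $y/y_0$ lie in $(1/L,L)$. Let $\mathcal{D}$ be the finite
set of operators $(\Lambda^{-1}\partial_p)^{\mathbf{a}}(y\partial_y)^j$
with $|\mathbf{a}|+j\leq d$. For $g\in\Gamma\backslash G$ we define
\[
\cN_L(f,y_0;g):=\sup_u\left|\int f(gz)\,|p|^{2iT}u(z)\,\frac{dp\,dy}{y}\right| ,
\]
where $u$ runs over the functions in $C_c^{\infty}(\Omega_L)$ with
\[
\sum_{D\in\mathcal{D}}\int|Du|^2\,\frac{dp\,dy}{y}\leq1 .
\]
\end{defn}

We abbreviate this to $\cN_L(g)$. The estimates below are uniform in $f$,
$T$, $Y$ and $y_0$.

\subsection*{Mean Square and Local Constancy}

\begin{lem}\label{mean square}
$\displaystyle\int_{\Gamma\backslash G}\cN_L(g)^2\,dg\ll Y^{-d}\|f\|^2$.
\end{lem}

\begin{proof}
Choose a real $\chi\in C_c^{\infty}(\rr^d\setminus\{0\})$ which equals $1$
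for $1/L\leq|p|\leq L$, and put $v_{g,y}(p)=\chi(p)|p|^{2iT}f(g(p,y))$.
Plancherel's theorem in $p$ and the Cauchy--Schwarz inequality give
\[
\cN_L(g)^2\ll\int_{y_0/L}^{Ly_0}I_y(g)\,\frac{dy}{y},\qquad
I_y(g):=\int\frac{|\widehat{v}_{g,y}(\xi)|^2}{(1+|\xi|^2/\Lambda^2)^{d}}\,d\xi .
\]
The weight is integrable, so there is a bounded function $\omega$ with
\[
I_y(g)=\Lambda^d\iint v_{g,y}(p)\overline{v_{g,y}(p')}\,
\omega(\Lambda(p-p'))\,dp\,dp' .
\]

Let $\chi_1\in C_c^{\infty}(\rr^d)$ be nonnegative with integral $1$. After
translating $p$ and $p'$, the average $\int\chi_1(x)I_y(gn_x)\,dx$ becomes
a Hermitian form in the function $p\mapsto f(g(p,y))$. Its kernel is
\[
\Lambda^d\omega(\Lambda(p-p'))\int\chi_1(x)\chi(p-x)\chi(p'-x)
\left(\frac{|p-x|}{|p'-x|}\right)^{2iT}dx ,
\]
and it vanishes unless $p$ and $p'$ lie in a fixed ball $B$. The
$x$-gradient of $\log|p-x|-\log|p'-x|$ has length
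\[
\frac{|p-p'|}{|p-x|\,|p'-x|}\asymp|p-p'| ,
\]
and its higher derivatives are $O(|p-p'|)$. Hence the kernel is
$O(\Lambda^d(1+T|p-p'|)^{-d-1})$. By Schur's test,
\[
\int\chi_1(x)I_y(gn_x)\,dx\ll(\Lambda/T)^d\int_B|f(g(p,y))|^2\,dp .
\]
Now integrate over $\Gamma\backslash G$. The measure $dg$ is right
invariant, and $\int|f(gz)|^2\,dg$ is the same multiple of $\|f\|^2$ for
every $z\in X$.
\end{proof}

For a small constant $c>0$ depending on $L$, let
\[
U:=\{n_x\overline{n}_{x'}:\ |x|,|x'|\leq c/Y\}.
\]

\begin{lem}\label{constancy}
If $m\in M$ and $b\in U$, then $\cN_L(g)\ll\cN_{2L}(gmb)$.
\end{lem}

\begin{proof}
Rotations preserve $|p|$ and $\Omega_L$, and they change the norm of a test
function by a bounded factor. So we may assume that $m$ is the identity. By
\eqref{nbar}, on $\Omega_{2L}$ the map $b$ has the form
\[
b(p,y)=(\tilde{p},\tilde{y})
=\big(p+Y^{-1}B_1(p,y^2),\ y+Y^{-1}yB_2(p,y^2)\big),
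\]
where $B_1$, $B_2$ and their derivatives are $O(c)$. The same holds for
$b^{-1}$, so $b^{-1}\Omega_L\subset\Omega_{2L}$.

Substitute $bz$ for $z$ in Definition \ref{seminorm}. This replaces $g$ by
$gb$ and $u$ by
\[
(|\tilde{p}|/|p|)^{2iT}\cdot(u\circ b)\cdot\mathcal{J},
\]
where $\mathcal{J}$ is the Jacobian with respect to $dp\,dy/y$. The first
factor equals $\exp(i\Lambda B_3(p,y^2))$ with a real function $B_3$ whose
derivatives are bounded. Since $\Lambda\geq1$ and $\Lambda y^2\ll1$,
repeated application of $\Lambda^{-1}\partial_p$ and $y\partial_y$ to this
factor and to $\mathcal{J}$ gives bounded functions. For the same reason
$b$ transforms these vector fields into combinations of one another, with
coefficients having that property. So the new test function has bounded
norm.
\end{proof}

\subsection*{Separation of Closed Geodesics}

\begin{lem}\label{separation}
The map
\[
(\sigma,s,m,b)\mapsto\Gamma g_{\sigma}a_smb\qquad
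(\sigma\in\cC_Y,\ 0\leq s<\ell_{\sigma}^*,\ m\in M,\ b\in U)
\]
has fibers of bounded cardinality.
\end{lem}

\begin{proof}
Fix $g\in G$ and suppose that $g=\gamma g_{\sigma}a_smb$ with
$\gamma\in\Gamma$. The element $\gamma\sigma\gamma^{-1}$ determines
$\sigma$ and $\gamma\Gamma_{\sigma}$, hence the coset
$\gamma g_{\sigma}MA$, and hence $b$. Because $0\leq s<\ell_{\sigma}^*$, it
also determines $s$ and $m$. So it suffices to count the elements of
$\Gamma$ of the form
\[
\sigma_i=g\,b_i^{-1}m_ia_{\ell_i}b_i\,g^{-1},\qquad
b_i\in U,\quad m_i\in M,\quad|\ell_i-2t|\leq2\log2 ,
\]
where $t=\log Y$. For two such elements,
$(ga_t)^{-1}\sigma_1\sigma_2^{-1}(ga_t)$ equals
\[
(a_{-t}b_1^{-1}a_t)\,m_1a_{\ell_1-2t}\,(a_tb_1b_2^{-1}a_{-t})\,
a_{2t-\ell_2}m_2^{-1}\,(a_{-t}b_2a_t).
\]
The $b_i$ are within $O(1/Y)$ of the identity, and $\mathrm{Ad}(a_{\pm t})$
has norm $O(Y)$. Thus each factor stays in a fixed compact subset of $G$.
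Since $\Gamma$ is cocompact, the number of its elements in a conjugate of a
fixed compact set is bounded.
\end{proof}

\begin{prop}\label{sieve}
For every choice of the elements $g_{\sigma}$,
\[
\sum_{\sigma\in\cC_Y}\int_0^{\ell_{\sigma}^*}
\cN_L(f,y_0;g_{\sigma}a_s)^2\,ds\ll Y^d\|f\|^2 .
\]
\end{prop}

\begin{proof}
We average the square of the inequality in Lemma \ref{constancy} over $M$
and over $U$, which has measure $\asymp Y^{-2d}$ for $dx\,dx'$. By the
formula for Haar measure and Lemma \ref{separation}, the sum is
$O(Y^{2d}\int_{\Gamma\backslash G}\cN_{2L}(g)^2\,dg)$. Now apply Lemma
\ref{mean square}.
\end{proof}

\section{Off-diagonal Terms}\label{section off}

We combine Propositions \ref{oscillatory} and \ref{sieve} to show that
pairs of distinct geodesics contribute little to the mean square of $K$.
Theorem \ref{correlation} will follow at once.

\subsection*{The Main Estimate}

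\begin{prop}\label{main}
Let $1\leq\mu\leq T^{1/4}$. Suppose that $f_1,f_2\in C^{\infty}(\XG)$ are
real and satisfy $|\nabla^jf_i|\ll_j\mu^j$ for all $j\geq0$. Then the
difference
\[
E:=\int_{\XG}\int_{\XG}f_1(z)f_2(z')|K(z,z')|^2\,dz'\,dz
-\int_{\XG}\int_Xf_1(z)f_2(z')|k_0(\dist(z,z'))|^2\,dz'\,dz
\]
is, up to a negligible term,
\[
O\Big(T^{d+\epsilon}\big(\mu^2e^R/T^3\big)^{\theta}\|f_1\|\,\|f_2\|\Big).
\]
\end{prop}

\begin{proof}
It is enough to prove this with $T^{d+3\epsilon}$ and $\epsilon<1/4$. By
\eqref{local weyl}, Lemma \ref{kernel} and Schur's test, both terms of $E$
are $O(T^d\|f_1\|\|f_2\|)$. So we may assume that
\begin{equation}\label{range}
\mu^2e^R\leq T^{3-3\epsilon}.
\end{equation}
The sum \eqref{pretrace} over $\Gamma$ has $O(T^{3d})$ nonzero terms, so we
may replace $k$ by $k_0$ in it. We expand the square and unfold the
integral over $z'$. The terms with equal group elements cancel the second
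term of $E$. Up to a negligible error we are left with
\begin{equation}\label{expanded}
E=\int_{\XG}\sum_{\gamma\neq1}\int_Xf_1(z)f_2(z')\,k_0(\dist(z,\gamma z'))\,
\overline{k_0(\dist(z,z'))}\,dz'\,dz .
\end{equation}

\emph{Step 1: Short times.} Suppose that $e^R\leq T^{1/2}$. We lift the
integral over $z$ to $X$ by means of a smooth compactly supported function
whose $\Gamma$-translates sum to $1$. Put $r_1=\dist(z,\gamma z')$,
$r_2=\dist(z,z')$, and let $\vartheta$ be the hyperbolic length of
$\nabla_z(r_1-r_2)$. On the support of the integrand
$|r_1-r_2|\leq4\epsilon_0$, and hence
\[
\ell_{\min}\leq\dist(z',\gamma z')\leq4\epsilon_0+O(e^R\vartheta).
\]
Thus $\vartheta\gg e^{-R}$. The Hessian of $r_i$ is $\coth r_i$ times the
metric on the orthogonal complement of $\nabla r_i$. It follows that the
higher covariant derivatives of $r_1-r_2$ are
$O(\vartheta+e^{-2R})=O(\vartheta)$. Each integration by parts in $z$
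therefore gains a factor $O(\mu e^R/T)=O(T^{-1/4})$, and $E$ is negligible.
From now on let $e^R\geq T^{1/2}$.

\emph{Step 2: Unfolding along closed geodesics.} We sort the elements
$\gamma$ in \eqref{expanded} into conjugacy classes. For $\sigma\in\cC$ the
variable $z$ then runs over $\Gamma_{\sigma}\backslash X$. Choose
$\chi\in C_c^{\infty}(1/2,2)$ with $\int\chi(e^s)\,ds=1$. A
$\Gamma_{\sigma}$-invariant integrable function $\Psi$ satisfies
\[
\int_{\Gamma_{\sigma}\backslash X}\Psi(z)\,dz
=\int_0^{\ell_{\sigma}^*}\int_X\chi(|z|)\Psi(g_{\sigma}a_sz)\,dz\,ds .
\]
Put $\delta=e^{-\ell_{\sigma}/2}$, $m=m_{\sigma}$ and
$g_{\sigma}'=g_{\sigma}a_{-\ell_{\sigma}/2}$, and substitute
$g_{\sigma}'a_sz'$ for $z'$. We obtain
$E=\sum_{\sigma}\int_0^{\ell_{\sigma}^*}E_{\sigma}(s)\,ds$, where
\begin{align*}
E_{\sigma}(s)=\int_X\int_X&\chi(|z|)\,f_1(g_{\sigma}a_sz)\,f_2(g_{\sigma}'a_sz')\\
&\times k_0(\dist(z,\delta^{-1}mz'))\,\overline{k_0(\dist(z,\delta z'))}\,dz'\,dz .
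\end{align*}
By \eqref{kernel cosh} and \eqref{two distances}, the product of the two
kernels is
\[
T^de^{-dR}\,e^{-iTF}\,\beta_1\Big(\log\frac{D_+}{\delta yy'}-R\Big)\,
\overline{\beta_1\Big(\log\frac{D_-}{\delta yy'}-R\Big)} .
\]
On its support $|F|\leq6\epsilon_0$. So Lemma \ref{gradient} applies, and
$\delta yy'\asymp e^{-R}$.

We split $\cC$ into the sets $\cC_Y$, with $Y$ a power of $2$, and insert
smooth dyadic partitions $y\asymp y_0$, $y'\asymp y_0'$. Only triples with
\begin{equation}\label{heights}
y_0,y_0'\ll1,\qquad y_0y_0'\asymp Ye^{-R}
\end{equation}
occur. There are $O(\log^2T)$ of them, and the number of $\sigma$ involved
is bounded by a power of $T$. Since $e^{-dR}(yy')^{-d}\asymp Y^{-d}$, the
corresponding piece of $E_{\sigma}(s)$ has the form
\begin{equation}\label{piece}
\Big(\frac{T}{Y}\Big)^d\iint f_1(g_{\sigma}a_sz)f_2(g_{\sigma}'a_sz')\,
\alpha_{\sigma}(z,z')\,e^{-iTF}\,\frac{dp\,dy}{y}\,\frac{dq\,dy'}{y'} .
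\end{equation}
The amplitude $\alpha_{\sigma}$ remains uniformly bounded under repeated
application of $\partial_p$, $\partial_q$, $y\partial_y$ and
$y'\partial_{y'}$.

\emph{Step 3: Reduction to the boundary.} The euclidean $z$-derivatives of
order $j$ of $f_1(g_{\sigma}a_sz)\alpha_{\sigma}$ are $O((\mu/y_0)^j)$. The
phase $F$ has bounded derivatives and $|\nabla_zF|\asymp1$. Integration by
parts in $z$ shows that \eqref{piece} is negligible if
$y_0\geq\mu T^{\epsilon-1}$. The same applies to $z'$. By \eqref{heights}
and \eqref{range}, the remaining triples satisfy
\begin{equation}\label{Y}
y_0,y_0'\leq\mu T^{\epsilon-1}\leq T^{-1/2},\qquad
Y\ll\mu^2e^RT^{2\epsilon-2}\leq T^{1-\epsilon}.
\end{equation}
In particular the results of Section \ref{section sieve} are available.

Now $F$ is a smooth function of $p,q,y^2,y'^2$, and $Ty^2$ and $Ty'^2$ are
bounded. So $e^{-iT(F-F_0)}$ can be absorbed into $\alpha_{\sigma}$. By
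\eqref{psi} the oscillating factor becomes
\[
e^{-iTF_0}=|p|^{2iT}|q|^{-2iT}e^{i\tau\psi(p,q)},\qquad
\Lambda\leq\tau:=T\delta<2\Lambda .
\]
For fixed $y$ and $y'$ the amplitude is supported in $\Sigma_0$. For a
suitable constant $L$, it is supported in the product of the sets
$\Omega_L$ attached to $y_0$ and to $y_0'$.

\emph{Step 4: The bilinear estimate.} By the Hahn--Banach theorem there are
functions $v_D\in L^2(dp\,dy/y)$, $D\in\mathcal{D}$, with
$\sum\|v_D\|^2\leq\cN_L(f_1,y_0;g_{\sigma}a_s)^2$ and
\[
\int f_1(g_{\sigma}a_sz)|p|^{2iT}u\,\frac{dp\,dy}{y}
=\sum_{D\in\mathcal{D}}\int v_D\,Du\,\frac{dp\,dy}{y}
\qquad(u\in C_c^{\infty}(\Omega_L)).
\]
As $f_2$ is real, $f_2(g_{\sigma}'a_sz')|q|^{-2iT}$ has a representation of
the same kind. Apply an operator from $\mathcal{D}$ in each of the
variables $z,z'$ to $\alpha_{\sigma}e^{i\tau\psi}$. Because
$\tau<2\Lambda$, the result is $e^{i\tau\psi}$ times an amplitude with the
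same support and the same bounds. We use Proposition \ref{oscillatory} for
each $y$ and $y'$, which range over sets of bounded logarithmic measure.
This shows that \eqref{piece} is
\[
\ll\Big(\frac{T}{Y}\Big)^{d-\theta}\cN_L(f_1,y_0;g_{\sigma}a_s)\,
\cN_L(f_2,y_0';g_{\sigma}'a_s).
\]

Finally we integrate over $s$ and sum over $\sigma\in\cC_Y$. The
$g_{\sigma}'$ are another admissible choice of the $g_{\sigma}$. So the
Cauchy--Schwarz inequality and Proposition \ref{sieve} bound the
contribution of the triple $(Y,y_0,y_0')$ by
\[
O\big(T^d(Y/T)^{\theta}\|f_1\|\,\|f_2\|\big).
\]
In view of \eqref{Y}, summation over the triples finishes the proof.
\end{proof}

\subsection*{Proof of Theorem \ref{correlation}}

We use Proposition \ref{main} with $\mu=1$. By \eqref{pretrace}, the first
term of $E$ equals
\[
\sum_{j,k}H(\lambda_j)\overline{H(\lambda_k)}\,
\langle f_1\phi_j,\phi_k\rangle\langle f_2\phi_k,\phi_j\rangle ,
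\]
which is $Q_T(R)$ up to a negligible error. In polar coordinates around
$z$, the second term is
\[
\vol(S^d)\int_0^{\infty}|k_0(s)|^2(\sinh s)^d\,C(s)\,ds
=b_nT^d\int_{\rr}|w(s-R)|^2C(s)\,ds+O(T^{d-1})
\]
by Lemma \ref{kernel}. The last error is admissible since $3\theta<1$. This
proves Theorem \ref{correlation}.

\section{The Wave Trace}\label{section trace}

A large trace forces the kernel $K$ to concentrate near the diagonal. We
exclude such a concentration with the help of Proposition \ref{main}.

\subsection*{Mass near the Diagonal}

\begin{lem}\label{near diagonal}
Let $1\leq\mu\leq T^{1/4}$, and let $V_{\mu}\subset\XG\times\XG$ be the set
of pairs at distance at most $1/\mu$. Then
\[
\int_{V_{\mu}}|K(z,z')|^2\,dz\,dz'\ll
T^d\mu^{-n}+T^{d+\epsilon}\big(\mu^2e^R/T^3\big)^{\theta}.
\]
\end{lem}

\begin{proof}
There are $O(\mu^n)$ nonnegative functions $f_i$ on $\XG$, each supported
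in a ball of radius $O(1/\mu)$, such that $|\nabla^jf_i|\ll_j\mu^j$ and
$\sum_if_i(z)f_i(z')\geq1$ on $V_{\mu}$. Both $\int f_i$ and $\|f_i\|^2$
are $O(\mu^{-n})$. A ball of radius $R+1$ in $X$ contains $O(e^{dR})$
points of any $\Gamma$-orbit, so
\[
\sum_{\gamma\in\Gamma}|k_0(\dist(z,\gamma z'))|^2\ll T^d .
\]
For the pair $(f_i,f_i)$ the second term of $E$ is therefore
$O(T^d\mu^{-2n})$. We apply Proposition \ref{main} and sum over $i$.
\end{proof}

\subsection*{Proof of Theorem \ref{trace}}

Let $h_1$ be the Fourier transform of a function in $C_c^{\infty}(-1,1)$,
chosen so that $h_1(t)=1+O(|t|^d)$. Put
\[
H_1(t)=h_1((t-T)/\mu)+h_1((-t-T)/\mu).
\]
The associated kernel $K_1$ on $\XG\times\XG$ is supported in $V_{\mu}$. By
\eqref{local weyl} its squared $L^2$-norm is
$\sum_j|H_1(\lambda_j)|^2\ll\mu T^d$, and
\[
\sum_jH(\lambda_j)=\sum_jH(\lambda_j)H_1(\lambda_j)+O(T^d\mu^{-d})
=\int_{V_{\mu}}KK_1\,dz\,dz'+O(T^d\mu^{-d}).
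\]
The Cauchy--Schwarz inequality and Lemma \ref{near diagonal} give
\[
\sum_jH(\lambda_j)\ll T^{d+\epsilon}
\Big(\mu^{-d}+\mu^{1+2\theta}\big(e^R/T^3\big)^{\theta}\Big)^{1/2}.
\]
We choose $\mu=(T^3e^{-R})^{\theta/(n+2\theta)}$. This lies between $1$ and
$T^{1/4}$, because $10\theta\leq n$. Since
$\kappa=d\theta/(2n+4\theta)$, Theorem \ref{trace} follows. The bound is
uniform for $w$ in bounded subsets of
$C_c^{\infty}(-\epsilon_0,\epsilon_0)$.

\section{Proof of Theorem \ref{constants}}

\subsection*{The Weyl Remainder}

We use extremal functions as Goldston and Gonek \cite{GG} do for the zeros
of the Riemann zeta function. Let $\mathbf{1}$ denote the indicator
function of $[0,\infty)$. By the spectrum of a function we mean the support
of its Fourier transform. For every $a>0$, Beurling's construction
\cite{Va} gives a bounded function $B_a\geq\mathbf{1}$ with spectrum in
$[-a,a]$ and $\int(B_a-\mathbf{1})=\pi/a$. We need a variant with rapid
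decay.

\begin{lem}\label{beurling}
For every $\epsilon>0$ there is a function $B\geq\mathbf{1}$ with
$\int(B-\mathbf{1})\leq\pi/3+\epsilon$ such that $B'$ is a Schwartz
function with spectrum in $(-3,3)$.
\end{lem}

\begin{proof}
Choose a Schwartz function $\chi$ with spectrum in $(-1,1)$ and
$0\leq\chi\leq1=\chi(0)$. Put
$B_0(x)=\int_{-\infty}^x\chi\big/\int_{\rr}\chi$. Then
$D=\mathbf{1}-B_0$ decreases rapidly. A sum of translates of $\chi$ with
rapidly decreasing coefficients gives a Schwartz function
$\Theta(x)\geq|xD(x)|$ with spectrum in $(-1,1)$. For $1<a<3$ and
$0<\eta<3-a$ put
\[
B(x)=B_0(x)+(B_a(x)-B_0(x))\chi(\eta x)+\eta\|\chi'\|_{\infty}\Theta(x).
\]
We have $B_a-B_0\geq D$ and
$|1-\chi(\eta x)|\leq\eta\|\chi'\|_{\infty}|x|$, so $B\geq\mathbf{1}$. All
derivatives of $B_a$ are bounded, so $B'$ has the required properties. As
$\eta\rightarrow0$, the integral of $B-\mathbf{1}$ tends to $\pi/a$. It
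remains to take $a$ close to $3$.
\end{proof}

Put $B^+=B$, $B^-(x)=1-B(-x)$, and
\[
H^{\pm}(t)=B^{\pm}((T-t)\log T)+B^{\pm}((T+t)\log T)-1 .
\]
The indicator function of $[-T,T]$ lies between $H^-$ and $H^+$. Both are
admissible in \eqref{selberg}, and both are $O(1)$ at the nonreal
$\lambda_j$. The first term on the right of \eqref{selberg} equals
\begin{equation}\label{identity term}
N_0(T)\pm\frac{b_n\vol(\XG)}{2\pi}\,\frac{T^d}{\log T}
\Big(\int_{\rr}(B-\mathbf{1})+o(1)\Big).
\end{equation}

For $u>0$ we have
$\widehat{H}^{\pm}(u)=2\,\mathrm{Re}\,(e^{-iTu}W^{\pm}(u))$, where
\[
W^{\pm}(u)=\frac{i}{2\pi u}\int_{\rr}(B^{\pm})'(x)\,e^{ixu/\log T}\,dx .
\]
These functions have bounded derivatives away from $u=0$, and they vanish
for $u\geq(3-\eta')\log T$ with some $\eta'>0$. By a partition of unity we
write $W^{\pm}$ as a function supported in $u\leq2$ plus $O(\log T)$
functions $w(u-R)$. Here $1\leq R\leq(3-\eta')\log T+1$, and the $w$ stay
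in a bounded subset of $C_c^{\infty}(-\epsilon_0,\epsilon_0)$. The first
part contributes $O(1)$ to the sum over $\cC$.

To each of the other parts we apply \eqref{selberg} with the function
\eqref{H}. The integral in \eqref{selberg} is then $k(0)$, which is
negligible by Lemma \ref{kernel}. So Theorem \ref{trace} gives
\[
\sum_{\sigma\in\cC}c_{\sigma}w(\ell_{\sigma}-R)e^{-iT\ell_{\sigma}}
\ll T^{d-\kappa\eta'/2}.
\]
Hence $\sum_jH^{\pm}(\lambda_j)$ is given by \eqref{identity term}. Letting
$\epsilon\rightarrow0$ in Lemma \ref{beurling} we obtain part (i).

\subsection*{The Quantum Variance}

Choose $w\neq0$ such that $h\geq0$. Then $Q_T$ is real and even. For fixed
$R$ we have
\[
T^{-d}Q_T(R)\rightarrow b_n\int_{\rr}|w(s-R)|^2C(s)\,ds .
\]
This is the usual consequence of Egorov's theorem and of the leading
singularity of the wave trace at time zero (\cite{DG}, \cite{Z90}); no
other singularity enters, since $2\epsilon_0<\ell_{\min}$. We use this for
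$|R|\leq1$, together with $Q_T(R)\ll T^d$, and we use Theorem
\ref{correlation} for larger $|R|$. As $f$ has mean zero, the function
$C(s)=\sum_j\Phi_{\lambda_j}(|s|)\langle f,\phi_j\rangle^2$ decays
exponentially.

Let $0<\eta<1$ and $R_0=(3-\eta)\log T$. The Fourier transform of
$R_0^{-1}(1-|R|/R_0)_+$ is nonnegative and equals $1$ at the origin.
Discarding the terms with $j\neq k$ we get
\begin{align*}
\sum_{\lambda_j\geq0}h(\lambda_j-T)^2\langle f\phi_j,\phi_j\rangle^2
&\leq\frac{1}{R_0}\int_{-R_0}^{R_0}\Big(1-\frac{|R|}{R_0}\Big)Q_T(R)\,dR\\
&=\frac{b_nT^d}{R_0}\Big(\int_{\rr}|w|^2\int_{\rr}C+o(1)\Big).
\end{align*}
We integrate over $2\leq T\leq T_1$. Since $\int h^2=2\pi\int|w|^2$, the
estimate \eqref{local weyl} shows that the left side becomes
\[
2\pi\int_{\rr}|w|^2\sum_{0\leq\lambda_j\leq T_1}
\langle f\phi_j,\phi_j\rangle^2+O(T_1^d).
\]
On the right side, $b_nT^d/R_0$ is replaced by
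$(1+o(1))\,b_nT_1^n/(n(3-\eta)\log T_1)$. We divide by
$N(T_1)\sim N_0(T_1)$ and let $\eta\rightarrow0$. This proves part (ii).

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{FNDB}

\bibitem[AN]{AN} N. Anantharaman, S. Nonnenmacher,
\emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov
manifold}, Ann. Inst. Fourier \textbf{57} (2007), 2465--2523.

\bibitem[Be]{Be} P. B\'erard, \emph{On the wave equation on a compact
Riemannian manifold without conjugate points}, Math. Z. \textbf{155}
(1977), 249--276.

\bibitem[BR]{BR} J. Bernstein, A. Reznikov, \emph{Sobolev norms of
automorphic functionals}, Int. Math. Res. Not. (2002), 2155--2174.

\bibitem[BDB]{BDB} F. Bonechi, S. De Bi\`evre, \emph{Exponential mixing and
$|\ln\hbar|$ time scales in quantized hyperbolic maps on the torus}, Comm.
Math. Phys. \textbf{211} (2000), 659--686.

\bibitem[BoR]{BoR} A. Bouzouina, D. Robert, \emph{Uniform semiclassical
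estimates for the propagation of quantum observables}, Duke Math. J.
\textbf{111} (2002), 223--252.

\bibitem[DG]{DG} J. J. Duistermaat, V. Guillemin, \emph{The spectrum of
positive elliptic operators and periodic bicharacteristics}, Invent. Math.
\textbf{29} (1975), 39--79.

\bibitem[DJ]{DJ} S. Dyatlov, L. Jin, \emph{Semiclassical measures on
hyperbolic surfaces have full support}, Acta Math. \textbf{220} (2018),
297--339.

\bibitem[DZ]{DZ} S. Dyatlov, J. Zahl, \emph{Spectral gaps, additive energy,
and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26}
(2016), 1011--1094.

\bibitem[Fa]{Fa} F. Faure, \emph{Semi-classical formula beyond the
Ehrenfest time in quantum chaos. (I) Trace formula}, Ann. Inst. Fourier
\textbf{57} (2007), 2525--2599.

\bibitem[FNDB]{FNDB} F. Faure, S. Nonnenmacher, S. De Bi\`evre,
\emph{Scarred eigenstates for quantum cat maps of minimal periods}, Comm.
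Math. Phys. \textbf{239} (2003), 449--492.

\bibitem[FP]{FP} M. Feingold, A. Peres, \emph{Distribution of matrix
elements of chaotic systems}, Phys. Rev. A \textbf{34} (1986), 591--595.

\bibitem[Ga]{Ga} R. Gangolli, \emph{The length spectra of some compact
manifolds of negative curvature}, J. Differential Geom. \textbf{12} (1977),
403--424.

\bibitem[GG]{GG} D. A. Goldston, S. M. Gonek, \emph{A note on $S(t)$ and
the zeros of the Riemann zeta-function}, Bull. Lond. Math. Soc. \textbf{39}
(2007), 482--486.

\bibitem[Hej]{Hej} D. Hejhal, \emph{The Selberg Trace Formula for
$PSL(2,\rr)$, Vol. I}, Lecture Notes in Math. 548, Springer, 1976.

\bibitem[Hel]{Hel} S. Helgason, \emph{Groups and Geometric Analysis}, Amer.
Math. Soc., 2000.

\bibitem[H\"o68]{Ho68} L. H\"ormander, \emph{The spectral function of an
elliptic operator}, Acta Math. \textbf{121} (1968), 193--218.

\bibitem[H\"o73]{Ho73} L. H\"ormander, \emph{Oscillatory integrals and
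multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973), 1--11.

\bibitem[Ko]{Ko} T. H. Koornwinder, \emph{Jacobi functions and analysis on
noncompact semisimple Lie groups}, in: Special Functions: Group Theoretical
Aspects and Applications, Reidel, 1984, 1--85.

\bibitem[Ra]{Ra} B. Randol, \emph{The Riemann hypothesis for Selberg's
zeta-function and the asymptotic behavior of eigenvalues of the Laplace
operator}, Trans. Amer. Math. Soc. \textbf{236} (1978), 209--223.

\bibitem[Re]{Re} A. Reznikov, \emph{A uniform bound for geodesic periods of
eigenfunctions on hyperbolic surfaces}, Forum Math. \textbf{27} (2015),
1569--1590.

\bibitem[Sc05]{Sc05} R. Schubert, \emph{Semiclassical behaviour of
expectation values in time evolved Lagrangian states for large times},
Comm. Math. Phys. \textbf{256} (2005), 239--254.

\bibitem[Sc07]{Sc07} R. Schubert, \emph{Semiclassical wave propagation for
large times}, arXiv:0705.0134.

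\bibitem[Va]{Va} J. D. Vaaler, \emph{Some extremal functions in Fourier
analysis}, Bull. Amer. Math. Soc. \textbf{12} (1985), 183--216.

\bibitem[Z90]{Z90} S. Zelditch, \emph{Quantum transition amplitudes for
ergodic and for completely integrable systems}, J. Funct. Anal. \textbf{94}
(1990), 415--436.

\bibitem[Z94]{Z94} S. Zelditch, \emph{On the rate of quantum ergodicity I:
Upper bounds}, Comm. Math. Phys. \textbf{160} (1994), 81--92.

\end{thebibliography}

\end{document}
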